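\documentclass[a4paper,twoside,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}

\keywords{WKB expansions, resurgence, Borel transform, entire potentials, Denjoy--Carleman--Ahlfors theorem.}
\subjclass[2020]{34M60, 34M40, 30D20, 30E15}
\begin{document}

\title[Resurgence for transcendental potentials]{The resurgence of WKB expansions\\ with transcendental potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the WKB expansions of a Schr\"odinger equation whose potential is an entire function of finite order $\rho$ are resurgent at all but at most $2\rho$ complex energies. Nothing is assumed about the number, position or multiplicity of the turning points. The bound is sharp: for each positive integer $n$, we construct a potential of order $n/2$ for which resurgence fails at exactly $n$ energies. For meromorphic potentials of order less than $4$, we obtain resurgence at almost every energy. The proofs combine a deformation of the multiple reflection series with a Denjoy--Carleman--Ahlfors theorem for paths of finite action.
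\end{abstract}
\maketitle

\section{Introduction}\label{section1}

We study the large $u$ expansions of the solutions of
\begin{equation}\label{ode}
\frac{d^2w}{dx^2}=\left(u^2Q(x)+uR(x,1/u)\right)w,\qquad Q(x)=V(x)-E.
\end{equation}
The potential $V$ is a non-constant meromorphic function in the plane and the energy $E$ is a complex number. The term $R(x,\varepsilon)$ is a polynomial in $\varepsilon$ with arbitrary meromorphic coefficients, so that \eqref{ode} includes the standard form used by Olver \cite[Chapter 10]{Olver}. When $Q(x)=1-e^{2x}$ and $R=0$, the solutions are Bessel functions of order $u$ and argument $ue^x$, and the expansions are those of Debye. Nemes \cite{Nemes1} obtained exact resurgence formulas for the related expansions of the Anger--Weber function by applying the method of Howls \cite{Howls} to an integral representation. He proposed differential equation methods for the range which that approach does not reach. A general potential offers no such integral representation, and the first question is whether its expansions are resurgent at all.

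For polynomial potentials, a positive answer was conjectured by Voros \cite{Voros} and \'Ecalle \cite{Ecalle}, and it underlies the exact WKB method of Delabaere, Dillinger and Pham \cite{DDP,DP}. A construction was proposed by Sternin and Shatalov \cite{SS} and re-examined by Getmanenko \cite{Getmanenko}, and Getmanenko and Tamarkin \cite{GT} established part of the required analytic continuation. The Borel summability theorems of Nemes \cite{Nemes2} and Nikolaev \cite{Nikolaev1} give the continuation near a ray. The work closest to ours is that of Nikolaev \cite{Nikolaev2}, which treats resurgence for meromorphic potentials with simple zeros on a compact Riemann surface. Compactness leaves only finitely many turning points, and it excludes such familiar potentials as
\begin{equation}\label{examples}
e^{-x^2},\qquad x+\cos x,\qquad \cos x+\cos(\sqrt2\,x),\qquad e^{-x}/x .
\end{equation}
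Our purpose is to treat all entire potentials of finite order. It turns out that resurgence can fail for them, but only at finitely many energies, and we find the best possible bound for the number of these energies.

We follow the terminology of Kamimoto and Sauzin \cite[Definitions 1.1 and 1.2]{KS}, which goes back to \cite{CNP}. A formal series $f=\sum_{n\ge0}f_nu^{-n}$ is \emph{resurgent} if its Borel transform
\[
\widehat f(\zeta)=\sum_{n=1}^\infty f_n\frac{\zeta^{n-1}}{(n-1)!}
\]
converges near $0$ and is endlessly continuable. The latter means that for each $\ell>0$ there is a finite set $F$ such that $\widehat f$ continues analytically along every Lipschitz path of length less than $\ell$ which starts at $0$ and afterwards avoids $F$. Resurgent series form an algebra, and the substitution of finitely many resurgent series without constant term into a convergent power series gives a resurgent series \cite[Theorem 1.3]{KS}. In particular, one may divide by a resurgent series whose constant term is not zero.

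Let $X$ be the plane with the zeros and poles of $Q$ and the poles of the coefficients of $R$ removed. For each local choice of $Q^{1/2}$ in $X$, the Riccati equation $y'+y^2=u^2Q+uR$ has a unique formal solution $y=uQ^{1/2}+\sum_{n\ge0}y_n(x)u^{-n}$. We call the equation \eqref{ode} \emph{resurgent} if the series
\begin{equation}\label{series}
\sum_{n=0}^\infty\frac{y_n(x_0)}{u^n}\qquad\text{and}\qquad \exp\left(\sum_{n=0}^\infty\frac1{u^n}\int_\gamma y_n(x)\,dx\right)
\end{equation}
are resurgent for every point $x_0$ and path $\gamma$ in $X$, and for both choices of the square root. The second series is the amplitude of the WKB solution. For closed paths it also yields the Voros symbols.

Our main result is the following.

\begin{theorem}\label{thm1}
Let $V$ be a transcendental function of finite order $\rho$ which is entire, or meromorphic with finitely many poles. There is a set of at most $2\rho$ complex numbers, depending only on $V$, such that \eqref{ode} is resurgent for every $E$ outside this set and for every $R$.
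\end{theorem}

This covers all the potentials in \eqref{examples}. If $\rho<\frac12$, there is no exceptional energy. The next theorem shows that the bound cannot be lowered and that a growth condition is needed.

\begin{theorem}\label{thm2}
Let $R=0$. For each positive integer $n$, there is an entire potential of order $\frac n2$ for which \eqref{ode} fails to be resurgent at exactly $n$ energies. There is also an entire potential of infinite order for which it fails at infinitely many energies.
\end{theorem}

For potentials with infinitely many poles, such as $x+\tan x$, $\Gamma(x)$ or a sum of elliptic functions with unrelated period lattices, we have the following result.

\begin{theorem}\label{thm3}
Let $V$ be a non-constant meromorphic function of order less than $4$. Then, for every $E$ outside a set of plane measure zero, \eqref{ode} is resurgent for every $R$.
\end{theorem}

The positive results are proved in two steps. We call an energy $E$ \emph{short} if there is a locally rectifiable path $\Gamma$ tending to infinity such that
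\begin{equation}\label{short}
\int_\Gamma|V(x)-E|^{1/2}\,|dx|<\infty .
\end{equation}
The first step shows that such paths are the only possible obstruction.

\begin{theorem}\label{thm4}
Let $V$ be any non-constant meromorphic function. If $E$ is not short, then \eqref{ode} is resurgent for every $R$.
\end{theorem}

The second step is to count the short energies. Theorem \ref{thm1} follows at once from Theorem \ref{thm4} and the next result.

\begin{theorem}\label{thm5}
A transcendental meromorphic function of finite order $\rho$ with finitely many poles has at most $2\rho$ short energies.
\end{theorem}

The Denjoy--Carleman--Ahlfors theorem gives the same bound for the number of finite asymptotic values of an entire function. It does not apply directly here, because \eqref{short} does not force $V$ to tend to $E$ along $\Gamma$, or even to be bounded there. In particular, paths belonging to different energies might cross infinitely often.

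We prove Theorem \ref{thm4} in Section \ref{section2}, and Theorems \ref{thm5} and \ref{thm3} in Section \ref{section3}. The potentials of Theorem \ref{thm2} are constructed in Section \ref{section4}. Section \ref{section5} describes the limits of these results, and Appendix \ref{appendixa} supplies two facts about subharmonic functions. The letters $C$ and $c$ denote positive constants which may change from line to line.

\section{Proof of the resurgence criterion}\label{section2}

We write the Borel transform as a sum of integrals over the positions of successive reflections, in the manner of Bremmer's series \cite{Bremmer}, and we continue it by moving the domains of integration. The use of a vector field which vanishes at the singular points is borrowed from the treatment of iterated convolutions by Sauzin \cite{Sauzin} and Kamimoto and Sauzin \cite{KS}. Here the field acts on whole paths, in the spirit of the path integral view of resurgence advocated by Kontsevich and Soibelman \cite{KoSo}. This makes its estimates independent of the number of reflections.

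\subsection{The flat surface}
Assume that $E$ is not short. Fix $x_0\in X$ and a branch of $Q^{1/4}$ there, and let $\widetilde X$ be the universal cover of $X$ based at $x_0$. The function
\[
z=2\int_{x_0}^xQ^{1/2}\,dx
\]
is a local coordinate everywhere on $\widetilde X$. We call $|dz|$ the flat metric, and we denote by $\partial\widetilde X$ the set of points added to $\widetilde X$ in its metric completion. The function $z$ extends continuously to these points.

For each $L$, the set
\begin{equation}\label{AL}
A_L=\{z(q):q\in\partial\widetilde X,\ \dist(x_0,q)\le L\}
\end{equation}
is finite. To see this, let $Y$ be the plane with the poles of $Q$ of order at least $2$ removed. A curve of finite flat length cannot tend to infinity, so it has a finite limit point. It converges to that point, because each crossing of a fixed small annulus around it costs a fixed length. Moreover, the limit belongs to $Y$. Let $\Sigma$ be the universal cover of the branched Riemann surface of $Q^{1/2}$ over $Y$. By the preceding observation, $\Sigma$ is a complete and locally compact length space, and so its closed balls are compact \cite[Proposition I.3.7]{BH}. The function $z$ is single-valued on $\Sigma$. The natural map $\widetilde X\to\Sigma$ does not increase distances, and its extension sends $\partial\widetilde X$ into the closed discrete set lying over $Y\setminus X$. Hence $A_L$ is finite. This is the only use we make of the assumption on $E$.

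Put $d(q)=\min(1,\dist(q,\partial\widetilde X))$ for $q\in\widetilde X$. This function is positive and has Lipschitz constant $1$. The local inverse of $z$ at $q$ continues to the disc of radius $d(q)$ about $z(q)$, and we write $q\oplus v$ for its value at $z(q)+v$. The points which can be reached from $x_0$ by a path of length at most $L$ on which $d\ge h>0$ form a relatively compact subset of $\widetilde X$. This follows by taking finitely many steps of length $h/2$ and using the continuity of $\oplus$.

We describe paths by their velocities. Let $\mathcal U$ be the set of those $g\in L^1[0,1]$ for which the curve $t\mapsto\int_0^tg$ lifts under $z$ to a path $\gamma_g$ in $\widetilde X$ starting at $x_0$. Write $d_g(t)=d(\gamma_g(t))$. If $g\in\mathcal U$, $v\in L^1[0,1]$ and $|\int_0^tv|<d_g(t)$ for all $t$, then
\begin{equation}\label{shift}
g+v\in\mathcal U\qquad\text{and}\qquad\gamma_{g+v}(t)=\gamma_g(t)\oplus\int_0^tv .
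\end{equation}
In particular, $\mathcal U$ is open. Finally, put $r_0=d(x_0)/8$, and let $x_*=x_0\oplus z_*$ with $|z_*|<r_0$.

\subsection{The Borel transform near the origin}\label{local}
The substitution
\begin{equation}\label{subst}
w=Q^{-1/4}e^{uz/2}(a+b),\qquad\frac{dw}{dx}=uQ^{1/4}e^{uz/2}(a-b)
\end{equation}
turns \eqref{ode} into
\begin{equation}\label{system}
\frac d{dz}\begin{pmatrix}a\\b\end{pmatrix}=\begin{pmatrix}0\\-ub\end{pmatrix}+M\begin{pmatrix}a\\b\end{pmatrix},\qquad
M=\frac14\frac{d\log Q}{dz}\begin{pmatrix}0&1\\1&0\end{pmatrix}+\frac{R(x,\varepsilon)}{4Q}\begin{pmatrix}1&1\\-1&-1\end{pmatrix},
\end{equation}
with $\varepsilon=1/u$. Until Subsection \ref{finish}, we regard $\varepsilon$ as an independent parameter, and all estimates are uniform for $|\varepsilon|\le1$. The matrix $M$ is holomorphic on $\widetilde X$. We number its rows and columns by $0$ and $1$, and denote the standard basis by $\mathbf e_0,\mathbf e_1$.

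A \emph{word} is a non-constant sequence $\mathbf j=(j_0,\ldots,j_n)$ of zeros and ones with $j_0=0$. Let $p$ be the first index for which $j_p=1$. Given $0=s_0\le s_1\le\cdots\le s_n\le s_{n+1}=1$, let $\chi_s$ be the function equal to $j_k$ on $(s_k,s_{k+1})$. Let $\Delta$ be the polytope of those $s$ for which $\int_0^1\chi_s=\frac12$. We use the $s_k$ with $1\le k\le n$, $k\ne p$, as oriented coordinates on $\Delta$. The remaining variable $s_p$ is an affine function of them with coefficients $0,\pm1$, and the volume of $\Delta$ is at most $1/(n-1)!$.

An \emph{admissible family over} $\zeta$ is a family $(g_s)_{s\in\Delta}$ in $\mathcal U$ such that $\gamma_{g_s}(1)=x_*$, $\int_0^1\chi_sg_s=\zeta$ and
\begin{equation}\label{admissible}
\|g_s\|_\infty\le\Lambda,\qquad d_{g_s}\ge1/\Lambda,\qquad\|g_s-g_{s'}\|_1\le\Lambda\sum_{k=1}^n|s_k-s_k'|
\end{equation}
for some $\Lambda$. To such a family we attach the integral
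\begin{equation}\label{integral}
I_{\mathbf j}[g]=\int_\Delta\ \prod_{k=1}^nM_{j_kj_{k-1}}\big(\gamma_{g_s}(s_k)\big)\bigwedge_{k\ne p}dz_k,\qquad z_k=z_k(s)=\int_0^{s_k}g_s .
\end{equation}
When $n=1$, this means evaluation at the single point of $\Delta$. We need two properties of these integrals.

First, by \eqref{admissible}, the functions $z_k$ are Lipschitz and their partial derivatives are at most $4\Lambda$ in modulus. The points $\gamma_{g_s}(s_k)$ lie in a compact set determined by $\Lambda$. We bound the Jacobian by Hadamard's inequality, as in Fredholm's theory of integral equations, and find
\begin{equation}\label{hadamard}
|I_{\mathbf j}[g]|\le\frac{C^nn^{n/2}}{(n-1)!},
\end{equation}
where $C$ depends on $\Lambda$ but not on the word. There are fewer than $2^n$ words for each $n$, so these bounds have a finite sum over all words.

Second, if $g$ and $g'$ are admissible families over the same $\zeta$, then
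\begin{equation}\label{stokes}
I_{\mathbf j}[g]=I_{\mathbf j}[g']\qquad\text{provided that}\quad\|g_s-g_s'\|_1<\min_td_{g_s}(t)\quad\text{for all }s .
\end{equation}
Indeed, put $z_0=0$, $z_{n+1}=z_*$ and $S=\sum_{k=0}^nj_k(z_{k+1}-z_k)$. The integrand of \eqref{integral} is the pull-back of a holomorphic form of top degree on the complex hypersurface $S=\zeta$ in $\widetilde X^n$, and such a form is closed. By \eqref{shift}, linear interpolation between $g$ and $g'$ gives a Lipschitz homotopy within this hypersurface. On a face $s_k=s_{k+1}$ of $\Delta$, we have $z_k=z_{k+1}$ throughout the homotopy. If this face is not empty, the letter $j_k$ occurs more than once in the word. The condition $z_k=z_{k+1}$ is then independent of $S=\zeta$, and so the form vanishes on the corresponding submanifold. Thus \eqref{stokes} follows from Stokes' theorem.

For $|\zeta|<r_0$, the functions
\begin{equation}\label{initial}
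g_s^\zeta=2\zeta\chi_s+2(z_*-\zeta)(1-\chi_s)
\end{equation}
are bounded by $d(x_0)/2$. They form an admissible family over $\zeta$, with $\Lambda$ independent of the word. By \eqref{hadamard}, the sum
\[
K(z_*,\zeta)=\sum_{\mathbf j}I_{\mathbf j}[g^\zeta]\,\mathbf e_{j_n}
\]
is holomorphic for $|z_*|,|\zeta|<r_0$, and also in $\varepsilon$.

To identify $K$, suppose that $z_*>0$, and solve \eqref{system} with the initial value $\mathbf e_0$ at $z=0$ by iteration in $M$. The value of the solution at $z_*$ is
\[
m(z_*)\mathbf e_0+\sum_{\mathbf j}\mathbf e_{j_n}\int_{0\le z_1\le\cdots\le z_n\le z_*}e^{-uS}\prod_{k=1}^nM_{j_kj_{k-1}}(z_k)\,dz_1\cdots dz_n,\qquad m(z_*)=\exp\int_0^{z_*}M_{00}\,dz .
\]
The coefficient of $z_p$ in $S$ is $-1$. For $0<\zeta<z_*$, the family \eqref{initial} gives an affine, orientation preserving parametrization of the slice $S=\zeta$ of the simplex. The solution therefore equals
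\[
m(z_*)\mathbf e_0+\int_0^{z_*}e^{-u\zeta}K(z_*,\zeta)\,d\zeta .
\]
Applying Watson's lemma to this expression and to its derivative in $z_*$, we see that
\begin{equation}\label{formal}
m(z)\mathbf e_0+\sum_{k=0}^\infty\frac{\partial_\zeta^kK(z,0)}{u^{k+1}}
\end{equation}
is a formal solution of \eqref{system} for $0<z<r_0$, and hence for $|z|<r_0$. Its Borel transform is $K$.

\subsection{A vector field on the space of paths}
Let $g\in\mathcal U$, and let $\chi$ be the indicator function of a measurable subset of $[0,1]$. Define
\[
\kappa(t)=\int_0^t\frac{|g|}{d_g},\qquad J_g(t,t')=\frac{\max\left(0,1-|\kappa(t)-\kappa(t')|\right)}{\sqrt{d_g(t)d_g(t')}},
\]
and
\begin{align*}
W(t)&=|g(t)|\int_0^1J_g(t,t')\big(\chi(t)-\chi(t')\big)|g(t')|\,dt',\\
D&=\int_0^1\!\!\int_0^1J_g(t,t')\chi(t)\big(1-\chi(t')\big)|g(t)||g(t')|\,dt\,dt' .
\end{align*}
These quantities satisfy
\begin{equation}\label{W}
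\int_0^1W=0,\qquad\int_0^1\chi W=D,\qquad\|W\|_1=2D,\qquad|W|\le2|g|,\qquad\left|\int_0^tW\right|\le d_g(t).
\end{equation}
The first three relations follow from the symmetry of $J_g$ and from the fact that $W\ge0$ where $\chi=1$ and $W\le0$ where $\chi=0$. For the last two, we use $|g|\,dt=d_g\,d\kappa$ and
\begin{equation}\label{harnack}
|\log d_g(t)-\log d_g(t')|\le|\kappa(t)-\kappa(t')| .
\end{equation}
These give $\int_0^1 J_g(t,t')|g(t')|\,dt'\le e^{1/2}$. By antisymmetry, only pairs of points on opposite sides of $t$ contribute to $\int_0^tW$, and their total contribution is at most $e^{1/2}d_g(t)/6$ in modulus.

We shall divide by $D$, so we must know when it is small. Let $F_L$ be the set of all finite sums
\[
\sum_i(\alpha_i-\alpha_i')\qquad\text{with}\quad\alpha_i,\alpha_i'\in A_{L+1}\cup\{0,z_*\}\quad\text{and}\quad\sum_i|\alpha_i-\alpha_i'|\le L+1 .
\]
Since $A_{L+1}$ is finite, the number of non-zero terms in such a sum is bounded. Thus $F_L$ is a finite set, and it contains $0$. We claim that there is an absolute constant $C_0\ge1$ such that, whenever $\gamma_g(1)=x_*$ and $\|g\|_1\le L$,
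\begin{equation}\label{lower}
C_0D^{1/2}\ge\min\left(1,\ \dist\left(\int_0^1\chi g,\ F_L\right)\right).
\end{equation}

To prove this, divide $[0,1]$ into the least number $N\geq 1$ of consecutive intervals $T_1,\ldots,T_N$ on which $\kappa$ has equal increments not exceeding $\frac14$. If $N>1$, these increments are at least $\frac18$. On each $T_i$, let $\chi'$ be constant and equal to a value which $\chi$ takes on at least half of $T_i$, with respect to the measure $|g|\,dt$. Let $d_i$ be the value of $d_g$ at the right endpoint of $T_i$.

Suppose that $N>1$. By \eqref{harnack}, the measures of $T_i$ and $T_{i+1}$ are comparable with $d_i$, and $J_g\ge c/d_i$ on $(T_i\cup T_{i+1})^2$, with absolute constants. Hence $T_i\times T_i$ contributes at least $c\int_{T_i}|\chi-\chi'||g|$ to $D$. If $\chi'$ jumps between $T_i$ and $T_{i+1}$, then one of $T_i\times T_{i+1}$ and $T_{i+1}\times T_i$ contributes at least $cd_i$. If instead $N=1$, there are no jumps and $J_g\ge\frac34$, so that $D\ge\frac34(\int_0^1|\chi-\chi'||g|)^2$. In both cases
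\begin{equation}\label{round}
\int_0^1|\chi-\chi'||g|+2\sum_{\text{jumps}}d_i\le C_0\max(D,D^{1/2}).
\end{equation}

We may assume that $C_0D^{1/2}<1$. At each jump we then have $d_i<1$, and so there is a point of $\partial\widetilde X$ within distance $2d_i$ of the corresponding point of $\gamma_g$. The value of $z$ at this boundary point belongs to $A_{L+1}$. Now $\int_0^1\chi'g$ is the sum of the increments of $z$ along the maximal arcs of $\gamma_g$ on which $\chi'=1$, and the moduli of these increments add up to at most $L$. Replace each endpoint which is a jump by the nearby boundary point. The sum becomes an element of $F_L$, and it changes by at most $2\sum_{\text{jumps}} d_i$. Together with \eqref{round}, this proves \eqref{lower}.

\subsection{The analytic continuation}
Fix $\ell>0$ and put $L=2\ell+1$. Consider a Lipschitz path of length less than $\ell$ which starts at $0$ and afterwards avoids $F_L$. After removing a short initial piece, we have a path $\zeta:[0,1]\to\mathbb C\setminus F_L$ with $|\zeta(0)|<r_0$. For each word and each $s\in\Delta$, consider the initial value problem
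\begin{equation}\label{flow}
\frac{\partial g}{\partial\tau}=\zeta'(\tau)\,v,\qquad v=\frac{W}{D},\qquad g\big|_{\tau=0}=g_s^{\zeta(0)}
\end{equation}
in $L^1[0,1]$, where $W$ and $D$ are formed with $g$ and $\chi=\chi_s$.

On any subset of $\mathcal U$ on which $\|g\|_1$ and $1/d_g$ are bounded, the kernels $J_g$ are bounded and
\[
\|J_g-J_{g'}\|_\infty\le C\|g-g'\|_1 .
\]
This follows from \eqref{shift} when $\|g-g'\|_1$ is small, and from boundedness otherwise. Hence $W\in L^1$ and $D$ are Lipschitz functions of $g$ on such a set. If $\|g\|_\infty$ is also bounded, they are Lipschitz functions of the pair $(g,\chi)\in L^1\times L^1$. Since $D>0$ initially by \eqref{lower}, the problem \eqref{flow} has a unique local solution.

As long as the solution exists, \eqref{W} gives
\[
\int_0^1g=z_*,\qquad\int_0^1\chi_sg=\zeta(\tau),\qquad\|g\|_1\le1+2\ell=L .
\]
The first identity and continuity show that $\gamma_g(1)=x_*$. By \eqref{lower}, we therefore have $D\ge D_0$, where $D_0>0$ depends only on the distance from the path $\zeta$ to $F_L$. Put $\mu=\|\zeta'\|_\infty/D_0$. The last two inequalities in \eqref{W} and Gronwall's lemma give
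\[
\|g\|_\infty\le e^{2\mu}\qquad\text{and}\qquad d_g\ge\tfrac12e^{-\mu}d(x_0).
\]
Consequently the solution exists for $0\le\tau\le1$. Denote it by $g_{\tau,s}$, and the corresponding $v$ by $v_{\tau,s}$. A further application of Gronwall's lemma yields
\[
\|g_{\tau,s}-g_{\tau,s'}\|_1+\|v_{\tau,s}-v_{\tau,s'}\|_1\le C\|\chi_s-\chi_{s'}\|_1\le C\sum_{k=1}^n|s_k-s_k'| .
\]
None of these constants depends on the word.

By \eqref{shift} and \eqref{W}, the functions $g_{\tau,s}+\sigma v_{\tau,s}$ with $|\sigma|<D_0/2$ form an admissible family over $\zeta(\tau)+\sigma$, with $\Lambda$ independent of $\tau$, $\sigma$ and the word. The corresponding integral \eqref{integral} is holomorphic in $\sigma$, because each $z_k$ is affine in $\sigma$. By \eqref{hadamard}, the formula
\[
K_\tau(\zeta(\tau)+\sigma)=\sum_{\mathbf j}I_{\mathbf j}[g_\tau+\sigma v_\tau]\,\mathbf e_{j_n}
\]
defines uniformly bounded holomorphic functions on the discs of radius $D_0/2$ about the points $\zeta(\tau)$. Since $\|v_{\tau,s}\|_1=2$, property \eqref{stokes} shows that $K_\tau$ and $K_{\tau'}$ agree near $\zeta(\tau)$ when $|\tau-\tau'|$ is small. It also shows that $K_0$ agrees with $K(z_*,\cdot)$ near $\zeta(0)$. The functions $K_\tau$ are therefore the analytic continuation of $K(z_*,\cdot)$ along the path.

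\subsection{Completion of the proof}\label{finish}
Write $K=\sum_{k\ge0}K^{(k)}\varepsilon^k$. By Cauchy's inequalities, the functions $K^{(k)}(z_*,\cdot)$ continue along the above path with a bound independent of $k$. Put $\varepsilon=1/u$ in \eqref{formal}, and call the resulting formal solution $(a,b)$. At $z_*$, its Borel transform is the sum of an entire function, which comes from $m$, and of the $k$-fold primitives of the $K^{(k)}$ taken from $0$. These primitives are bounded near the path by $C(\ell+1)^k/k!$. Hence $a(z_*)$ and $b(z_*)$ are resurgent whenever $|z_*|<r_0$.

The constant term of $a$ is not zero, and that of $b$ vanishes. The series $ub$ is resurgent, since its Borel transform is the derivative of that of $b$. By \eqref{subst},
\[
y-uQ^{1/2}=-2Q^{1/2}\frac{ub}{a+b},\qquad
\exp\int_{x_0}^{x_*}\big(y-uQ^{1/2}\big)\,dx=\frac{Q^{1/4}(x_0)}{Q^{1/4}(x_*)}\,\frac{a(z_*)+b(z_*)}{a(0)+b(0)} .
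\]
Both series in \eqref{series} are thus resurgent when $\gamma$ lies in a small neighbourhood of $x_0$. For a general $\gamma$, the second series is a finite product of series belonging to short paths. This proves Theorem \ref{thm4}.

\section{Bounds for the set of exceptional energies}\label{section3}

\subsection{Case (i): finitely many poles}
We prove Theorem \ref{thm5}. Let $P$ be a non-zero polynomial for which $PV$ is entire, and choose $r_1\ge 1$ so that the zeros of $P$ lie in $|x|<r_1$. We may assume that all paths lie in $|x|\geq r_1$.

\subsubsection{A pointwise bound}
Let $\Gamma$ satisfy \eqref{short}. We show that, for some integer $m\geq 0$,
\begin{equation}\label{poly}
|V(x)|\le C(1+|x|)^m
\end{equation}
at every point of $\Gamma$.

Put $q=P\cdot(V-E)$, fix $x\in\Gamma$ with $q(x)\ne0$, and let $\delta(x')$ be the distance from $x$ to $x'$ in the metric $|q|^{1/2}|dx|$. The function $\log\delta$ is subharmonic (see Appendix \ref{appendixa}). By \eqref{short}, we have $\delta\le\Lambda:=C(1+|x|)^{\deg P}$ on an arc of $\Gamma$ which joins $x$ to the circle $|x'-x|=1$. Since $q$ has order $\rho$, we also have
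\[
\log^+(\delta/\Lambda)\le N:=C(1+|x|)^{\rho+1}
\]
inside that circle. The constants do not depend on $x$, and we take them greater than $1$.

The Beurling--Milloux inequality \cite[Chapter 6]{Hayman} states that a subharmonic function which is at most $N$ in the unit disc, and is non-positive somewhere on each concentric circle, is at most $\frac4\pi N\arctan\sqrt r$ at radius $r$. Hence $\delta\le e^2\Lambda$ on the circle $|x'-x|=N^{-2}$. The function $\log(\delta(x')/|x'-x|)$ is subharmonic for $x'\ne x$ and tends to $\frac12\log|q(x)|$ at $x$. By the maximum principle, $|q(x)|^{1/2}\le e^2\Lambda N^2$, which proves \eqref{poly}.

\subsubsection{A substitute for Lindel\"of's theorem}\label{lindelof}
Let $E_1\ne E_2$. For $j=1,2$, let $\Gamma_j$ be a simple, locally finite polygonal path to infinity which satisfies \eqref{short} with $E=E_j$. A \emph{lens} is a Jordan domain bounded by a subarc of $\Gamma_1$ and a subarc of $\Gamma_2$ with the same two endpoints. We call these endpoints the vertices, and we allow one of them to be $\infty$. A \emph{chain} is one of the following:
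\begin{itemize}
\item[(a)] an infinite sequence of bounded lenses $D_k$, possibly overlapping, with vertices $p_{k-1}$ and $p_k$, where the points $p_0,p_1,\ldots$ occur in this order on both paths and tend to infinity;
\item[(b)] a single lens $D_1$ with vertices $p_0$ and $\infty$.
\end{itemize}
We shall prove that \emph{an estimate of the form \eqref{poly} cannot hold on the union of the lenses of a chain.}

Suppose that it does. Map the strip $0<\Im s<1$ conformally onto $D_k$ by $\varphi_k$, so that the lower edge goes to $\Gamma_1$ and the upper edge to $\Gamma_2$. In case (b), we number the paths so that $+\infty$ goes to $\infty$. Write $s=t+i\eta$, and put
\[
f_{0,k}=|\varphi_k'|,\qquad f_{j,k}=|V\circ\varphi_k-E_j|^{1/2}|\varphi_k'|\quad(j=1,2).
\]
For a large integer $N$ and $j=0,1,2$, define
\[
\ell_j(\eta)=\sum_{k=1}^N\int_{-\infty}^{\infty}f_{j,k}(t+i\eta)\,dt\quad\text{in case (a)},\qquad
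\ell_j(\eta)=\int_{-\infty}^{\infty}\frac{f_{j,1}(t+i\eta)}{|1+e^{t+i\eta-N}|^{4m+9}}\,dt\quad\text{in case (b)} .
\]
The constants below are independent of $N$. By \eqref{short},
\begin{equation}\label{edges}
\ell_1(0)\le C,\qquad\ell_2(1)\le C .
\end{equation}
With $c_0=|E_1-E_2|^{1/2}$, the subadditivity of the square root gives
\begin{equation}\label{triangle}
\ell_1\le\ell_2+c_0\ell_0,\qquad\ell_2\le\ell_1+c_0\ell_0,\qquad c_0\ell_0\le\ell_1+\ell_2 .
\end{equation}
Since $\varphi_k$ is univalent, Bieberbach's inequality for the second coefficient gives
\begin{equation}\label{koebe}
|\varphi_k''(s)/\varphi_k'(s)|\le4/\min(\eta,1-\eta).
\end{equation}

Put $\lambda=\ell_0(\frac12)$. This is finite, by \eqref{koebe} and because $\varphi_k'$ decays exponentially towards a finite vertex. The images of the line $\eta=\frac12$ join $p_0$ to infinity, so $\lambda\to\infty$ as $N\to\infty$. Integrating \eqref{koebe} vertically, we get
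\begin{equation}\label{same}
\ell_0(\eta)\le C_\eta\lambda\qquad(0<\eta<1).
\end{equation}
We also have
\begin{equation}\label{middle}
\ell_j(\tfrac12)\le C\lambda^{1+m/2}\qquad(j=1,2).
\end{equation}
In case (a), this follows from \eqref{poly}, since $|\varphi_k|\le|p_0|+\lambda$ on the middle line for $k\le N$. In case (b), we have $|\varphi_1|\le C\lambda$ on the middle line for $t\le N$. For $t\ge N$, \eqref{koebe} shows that both $|\varphi_1'|$ and $|\varphi_1|$ are at most $C\lambda e^{8(t-N)}$ on that line, and the weight absorbs the resulting factor $e^{(4m+8)(t-N)}$.

The functions $\log\ell_j$ are convex, including at the edges where they are finite (see Appendix \ref{appendixa}). Take $\eta_0=1/(4+2m)$. By \eqref{edges}, \eqref{middle} and convexity on each half of $[0,1]$,
\[
\ell_1(\eta_0)\le C\lambda^{1/2},\qquad\ell_2(1-\eta_0)\le C\lambda^{1/2}.
\]
Then \eqref{triangle} and \eqref{same} give $\ell_1(1-\eta_0)\le C\lambda$ and $\ell_2(\eta_0)\le C\lambda$. Using convexity on $[\eta_0,1-\eta_0]$, we arrive at
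\[
c_0\lambda\le\ell_1(\tfrac12)+\ell_2(\tfrac12)\le C\lambda^{3/4},
\]
which is impossible for large $N$.

\subsubsection{Counting the energies}
Let $E_1,\ldots,E_n$ be distinct short energies, with paths $\Gamma_1,\ldots,\Gamma_n$. Approximate successive compact pieces of these paths by polygons in general position, with summable errors in \eqref{short}, and erase all loops. We may thus assume that the paths are simple, locally finite polygons, any two of which meet in a discrete set. The bound \eqref{poly} holds on all of them with a common $m$. Write
\[
P(x)V(x)=P_1(x)+x^{m+\deg P}\,V_1(x),
\]
where $P_1$ is a polynomial of degree less than $m+\deg P$. Then $V_1$ is a transcendental entire function of order $\rho$, and it is bounded on the paths. Conversely, \eqref{poly} holds on any subset of $|x|\geq r_1$ on which $V_1$ is bounded.

Suppose that two of the paths, say $\Gamma_1$ and $\Gamma_2$, meet infinitely often. Let $p_0$ be a common point. Given $p_{k-1}$, let $p_k$ be the first later point of $\Gamma_2$ which lies on the part of $\Gamma_1$ beyond $p_{k-1}$. The two arcs between $p_{k-1}$ and $p_k$ meet only at their ends, so we obtain a chain of type (a). By the maximum principle, $V_1$ is bounded on the union of its lenses. Their boundaries tend to infinity and $V_1$ is not constant, so only finitely many of them meet the disc $|x|\le r_1$. Discarding an initial part of the chain, we contradict the result of \S\ref{lindelof}.

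The paths are therefore disjoint outside a large square centred at $0$, and we start each of them at its last point on that square. If $n\ge2$, they divide the exterior of the square into $n$ regions. Each region is a chain of type (b), once its boundary arc on the square is attached to one of its two paths. By \S\ref{lindelof}, $V_1$ is unbounded in each region, although it is bounded on the boundary. For large $H$, the set $\{|V_1|>H\}$ thus has at least $n$ components. By the Denjoy--Carleman--Ahlfors theorem \cite[Chapter 8]{Hayman}, an entire function with this property has order at least $n/2$. If $n=1$, we use Wiman's theorem instead: a non-constant entire function which is bounded on a path to infinity has order at least $\frac12$ \cite[Chapter 6]{Hayman}. In either case $n\le2\rho$. This proves Theorems \ref{thm5} and \ref{thm1}.

\subsection{Case (ii): order less than $4$}
To prove Theorem \ref{thm3}, it is enough to show that the short energies have measure zero. Choose $\rho'<4$ greater than the order of $V$, and use the spherical metric $|dE|/(1+|E|^2)$ in the energy plane. Let $\ell(s)$ be the length of the image under $V$ of the circle $|x|=s$. The area of the image of $|x|\le2r$, counted with multiplicity, is $\mathcal O(r^{\rho'})$. By the Cauchy--Schwarz inequality,
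\[
\int_r^{2r}\ell(s)\,ds=\mathcal O\big(r^{1+\rho'/2}\big).
\]
The set $N_r(s)$ of energies within distance $4r^{-2}$ of the image of this circle has area $\mathcal O(r^{-2}\ell(s)+r^{-4})$. Let $B_r$ consist of the energies which belong to $N_r(s)$ for at least half of the values $s\in[r,2r]$. By Fubini's theorem, the area of $B_r$ is $\mathcal O(r^{\rho'/2-2})$.

If $E$ is short, then
\[
\int_r^{2r}\min_{|x|=s}|V(x)-E|^{1/2}\,ds\le1
\]
for all large $r$, and this implies that $E\in B_r$. The areas of the sets $B_{2^k}$ tend to zero, so the short energies form a null set. Theorem \ref{thm3} now follows from Theorem \ref{thm4}.

\section{Non-resurgent expansions}\label{section4}

In this section $V$ is entire and $R=0$. It is convenient to use the coordinate $\xi=-z$. We denote the local inverse of $\xi$ at $x_0$ by $x(\xi)$. Consider the series
\[
f=\frac ba\bigg|_{x=x_0}=\frac{uQ^{1/2}-y}{uQ^{1/2}+y}\bigg|_{x=x_0},
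\]
which is resurgent if the equation is. We shall arrange that $\widehat f$ has singular points in infinitely many directions within a bounded distance of the origin.

\subsection{Turning points and singularities}\label{visible}
Suppose that $x(\xi)$ continues analytically along a segment $[0,\omega)$, and that it tends to a zero of $Q$ as $\xi\to\omega$. We show that \emph{$\widehat f$ cannot be continued analytically along $[0,\omega]$.} In Dingle's terminology \cite{Dingle}, $\omega$ is a singulant. The argument recovers the coefficient of the equation from $\widehat f$, as in Simon's approach to inverse spectral theory \cite{Simon}.

With $\beta=\frac14\,d\log Q/d\xi$, the system \eqref{system} reads $a_\xi=\beta b$, $b_\xi=ub+\beta a$. Divide the formal solution of Subsection \ref{local} by $a(0)$. The Borel transforms of its components are then holomorphic near $\xi=\zeta=0$, and they satisfy
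\[
\widehat a_\xi=\beta\widehat b,\qquad\widehat b_\xi-\widehat b_\zeta=\beta\widehat a,\qquad\widehat a(0,\zeta)=0,\qquad\widehat b(0,\zeta)=\widehat f(\zeta),\qquad\widehat b(\xi,0)=-\beta(\xi).
\]
Integration along the characteristics gives
\[
\widehat a(\xi,\zeta)=\int_0^\xi\beta(s)\widehat b(s,\zeta)\,ds,\qquad
\widehat b(\xi,\zeta)=\widehat f(\xi+\zeta)+\int_0^\xi\beta(s)\widehat a(s,\xi+\zeta-s)\,ds .
\]
Iterating these equations and putting $\zeta=0$, we obtain for small $\xi$
\begin{equation}\label{inverse}
-\beta(\xi)=\sum_{k=0}^\infty\int\beta(s_1)\cdots\beta(s_{2k})\,\widehat f(\xi-s_{2k}+s_{2k-1}-\cdots+s_1)\,ds_1\cdots ds_{2k},
\end{equation}
where $s_1,\ldots,s_{2k}$ lie in this order on $[0,\xi]$. The argument of $\widehat f$ also lies on that segment.

If $\widehat f$ continued along $[0,\omega]$, then \eqref{inverse} would hold on $[0,\omega)$ by analyticity. It would follow that
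\[
|\beta(\xi)|\le C\exp\int_0^\xi|\beta(s)|\,|ds| .
\]
At a zero of order $\nu$, however, $\beta(\xi)\sim\frac{\nu}{2(\nu+2)}(\xi-\omega)^{-1}$. The left-hand side is then of exact order $|\xi-\omega|^{-1}$, while the right-hand side is $\mathcal O(|\xi-\omega|^{-1/2})$. This contradiction proves the assertion.

\subsection{The potentials}
Let $\tau>0$ be given by $\cosh\tau=2$, and let $t_1,\ldots,t_8$ be the zeros $\pm\pi\pm i\tau$, $\pm3\pi\pm i\tau$ of $2+\cos t$. The functions
\[
G(t)=\frac{2+\cos t}{(t-t_1)\cdots(t-t_8)},\qquad H(t)=\left(\frac{\sin t}t\right)^{10}
\]
are even, entire, of exponential type, and real on the real axis. Define
\[
V_n(x)=xG(x^{n/2})+\int_0^xH(s^{n/2})\,ds,\qquad V_\infty(x)=G(e^{x/2})+\int_0^xH(e^{s/2})\,ds .
\]
These are transcendental entire functions, and $V_n$ has order at most $n/2$. They satisfy
\begin{equation}\label{symmetry}
V_n(e^{2\pi i/n}x)=e^{2\pi i/n}V_n(x),\qquad V_\infty(x+2\pi i)=V_\infty(x)+2\pi i .
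\end{equation}
Each tends to a positive limit $E_0$ as $x\to+\infty$, and we take $E=E_0$. Put $t=x^{n/2}$ in the first case and $t=e^{x/2}$ in the second. Estimating the tail of the integral of $H$, we find
\begin{equation}\label{funnel}
Q(x)\,dx^2=c\,t^{-2\alpha}\big(2+\cos t+o(1)\big)\,dt^2\qquad\text{as }\Re t\to+\infty,
\end{equation}
uniformly for bounded $\Im t$. Here $\alpha=5-3/n$ or $\alpha=5$, respectively, so that $\alpha\ge2$.

Choose $x_0>0$ with $Q>0$ on $[x_0,+\infty)$, and take $Q^{1/2}$ negative there. Then $\xi$ maps this half-line onto a finite interval $[0,\xi_\infty)$. For large $k$, let $x_k$ be the point with $t=(2k+1)\pi$. By Hurwitz's theorem, $Q$ has a zero near $t=(2k+1)\pi+i\tau$, and its flat distance from $x_k$ is less than $C_1k^{-\alpha}$.

We claim that, for large $k$, every path of flat length at most $C_1k^{-\alpha}$ which starts on $[x_0,x_k]$ is bounded. Outside the discs of radius $\frac12$ about its zeros, $|2+\cos t|$ has a positive lower bound. Fix $T\ge4$, and consider the square of side $2T$ in the $t$-plane with a real centre $t'$. If $t'$ exceeds a number depending on $T$, then by \eqref{funnel} any path from $t'$ to the boundary of the square has flat length at least $cT(t')^{-\alpha}$, where $c$ is independent of $T$. We choose $T$ so large that this exceeds $C_1k^{-\alpha}$ whenever $t'\le(2k+1)\pi$. The remaining starting points form a compact set independent of $k$, and for them the claim holds as soon as $k$ is large.

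Let $h_k>0$ be the largest number such that $x(\xi)$ continues analytically to the $h_k$-neighbourhood $U_k$ of the segment $[0,\xi(x_k)]$. The identity $4Q(x(\xi))x'(\xi)^2=1$ shows that $x(\xi)$ omits the zeros of $Q$. Hence $h_k\le C_1k^{-\alpha}$. Since $U_k$ is convex and $h_k$ is maximal, $x(\xi)$ has a singular point $\omega_k$ on the boundary of $U_k$.

Join the segment to $\omega_k$ by a line of length $h_k$. By the claim, the image of this line is bounded. It has finite flat length, so it converges, and its limit must be a zero of $Q$ because $\omega_k$ is singular. The map $x(\xi)$ from the convex set $U_k$ to the flat metric does not increase distances. It therefore has the same limit along $[0,\omega_k)$. By Subsection \ref{visible}, $\widehat f$ cannot be continued along $[0,\omega_k]$.

By \eqref{funnel}, $\xi_\infty-\xi(x_k)$ is of order $k^{1-\alpha}$, which is much larger than $h_k$. Thus $x(\xi)$ is analytic at the two real boundary points of $U_k$ when $k$ is large, and
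\[
0<|\Im\omega_k|\le C_1k^{-\alpha},\qquad|\omega_k|<\xi_\infty+1 .
\]
In particular, infinitely many of the $\omega_k$ are distinct. Distinct ones lie on distinct rays from the origin, since each is the first singular point of $x(\xi)$ on its ray. Every finite set is therefore disjoint from one of the segments $(0,\omega_k]$, and $\widehat f$ is not endlessly continuable.

We have shown that \eqref{ode} is not resurgent at $E_0$. By \eqref{symmetry}, the equation for $V_n$ at the energy $e^{2\pi ij/n}E_0$ is obtained from this one by rotating $x$ and $u$, so it is not resurgent either. This gives $n$ exceptional energies. Theorem \ref{thm1} shows that there are no others and that the order of $V_n$ is exactly $n/2$. For $V_\infty$, all the energies $E_0+2\pi ij$ with $j\in\mathbb Z$ are exceptional, and so its order is infinite. The proof of Theorem \ref{thm2} is complete.

\section{Discussion}\label{section5}

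The proof of Theorem \ref{thm4} uses only the finiteness of the sets $A_L$ in \eqref{AL}, which is a property of the classical action. This property can also hold at a short energy. For example, the energy $0$ is short for $V(x)=e^{2x}$, but with $R=0$ each $A_L$ has at most one element, and the equation is resurgent. In Section \ref{section4}, the failure comes from infinitely many turning points within a bounded flat distance. We do not know whether every such accumulation destroys resurgence.

Theorem \ref{thm2} concerns endless continuability. Its proof uses only straight segments, so it also applies to the variant in \cite{KS} in which the total turning of the paths is bounded. It does not exclude continuability without cuts, the widest of \'Ecalle's notions. Nor do we know whether the number $4$ in Theorem \ref{thm3} is best possible.

Finally, our estimates do not bound the Borel transform by an exponential at infinity. They therefore do not give Borel summability, or explicit remainder formulas of the kind found in \cite{Nemes1}. It would be interesting to determine which entire potentials of finite order have expansions that are also Borel summable in almost every direction.

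\appendix
\section{}\label{appendixa}

We prove the two facts about subharmonic functions used in Section \ref{section3}. Both are versions of classical results.

Let $q\not\equiv0$ be entire, and let $\delta$ be the distance from a fixed point in the metric $|q|^{1/2}|dx|$. For $\epsilon>0$, the metric $(|q|^2+\epsilon)^{1/4}|dx|$ is smooth and complete. Its curvature is non-positive, because the logarithm of its density is subharmonic. By the Cartan--Hadamard theorem and Laplacian comparison, the corresponding distance $\delta_\epsilon$ is smooth away from the fixed point, with $|\nabla\delta_\epsilon|=1$ and $\Delta\delta_\epsilon\ge1/\delta_\epsilon$ in that metric. Hence $\log\delta_\epsilon$ is subharmonic. As $\epsilon$ decreases to $0$, $\delta_\epsilon$ decreases to $\delta$, and so $\log\delta$ is subharmonic.

The convexity of $\log\ell_j$ is a form of the theorem of Hardy, Ingham and P\'olya \cite{HIP}. Let $f$ be one of the integrands in \S\ref{lindelof}, including the weight in case (b). Then $\log f$ is subharmonic in the strip. Since the lens is polygonal, $f$ extends continuously to the edges, except at a discrete set of points where it has at most a power singularity. From \eqref{koebe} and \eqref{poly},
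\[
\log f(t+i\eta)\le C\left(1+|t|+\log\frac1{\eta(1-\eta)}\right).
\]
Let $0\le\eta_1<\eta_2\le1$, and suppose that $f$ is integrable on the lines at these heights. In the rectangle $|t|<T$, $\eta_1<\eta<\eta_2$, the function $\log f$ is bounded above by the harmonic average of its boundary values. Seen from a fixed point, the harmonic measure on the vertical sides has a density which decays exponentially in $T$. By the last estimate, the contribution of $\log^+f$ on those sides tends to $0$. Thus $\log f$ is bounded above by its Poisson integral in the strip $\eta_1<\eta<\eta_2$.

For $\eta=(1-\theta)\eta_1+\theta\eta_2$, Jensen's inequality now gives
\[
f(t+i\eta)\le\left(\int_{-\infty}^\infty \Pi_1(t-t')f(t'+i\eta_1)\,dt'\right)^{1-\theta}\left(\int_{-\infty}^\infty \Pi_2(t-t')f(t'+i\eta_2)\,dt'\right)^{\theta},
\]
where $\Pi_1$ and $\Pi_2$ are the Poisson kernels of the two edges, normalized to have integral $1$. We integrate in $t$, sum over the lenses, and apply H\"older's inequality. The result is $\ell_j(\eta)\le\ell_j(\eta_1)^{1-\theta}\ell_j(\eta_2)^\theta$, as required.

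\end{document}
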